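# The transmission spectrum of a smooth isotropic medium can be the whole complex plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every known proof that isotropic transmission eigenvalues are discrete imposes a condition on the contrast. We show that discreteness is false in general. In any smooth bounded domain, in any dimension $d\ge2$, any compactly supported inhomogeneity can be given an arbitrarily thin and weak smooth coating after which every complex number is a transmission eigenvalue. The same holds for every smooth positive artificial background. We also construct a smooth medium whose far field operator fails to be injective on a dense set of wave numbers.

## 1. Introduction

Let $D\subset\mathbb R^d$, $d\ge2$, be a bounded domain, $n$ a real refractive index and $n_b$ a real background index. A number $k\in\mathbb C$ is a *transmission eigenvalue* if

$$
\Delta u+k^2nu=0,\qquad \Delta v+k^2n_bv=0\quad\text{in }D,\qquad u-v\in H^2_0(D)\tag{1}
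$$

has a nonzero solution $(u,v)\in L^2(D)^2$. The classical problem has $n_b=1$. Other choices are the artificial backgrounds of Audibert, Chesnel and Haddar [1].

Sampling and factorization methods in inverse scattering are justified at wave numbers that are not transmission eigenvalues. The inside-outside duality [1, 10] detects an eigenvalue by approaching it through such wave numbers. A basic question is therefore whether the eigenvalues form a discrete set whenever $n\not\equiv n_b$.

### Previous results

For contrasts of one sign, discreteness goes back to Colton, Kirsch and Päivärinta [5] and to Rynne and Sleeman [15]. Sylvester [16] showed that it suffices for the contrast to have one sign and be bounded away from zero near $\partial D$; see also [13, 14]. Lakshtanov and Vainberg [12] and Vodev [17] treat smooth contrasts that vanish on $\partial D$ to a fixed finite order.

When the contrast changes sign on $\partial D$, Bonnet-Ben Dhia and Chesnel [2] showed that the Fredholm property can fail. This does not decide whether the eigenvalues are discrete. Non-discrete examples are known for anisotropic media, where the two equations have different principal parts [4, 11]. To my knowledge none was known for (1).

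The 2026 survey of Cakoni and Vogelius [3, §2.2] lists the spectrum of (1), without conditions on the contrast, as a long-standing open problem. The question also arises in thermoacoustic tomography [6].

### New results

**Theorem 1.** *Let $D\subset\mathbb R^d$, $d\ge2$, be a bounded domain with $C^\infty$ boundary, and let $n_b\in C^\infty(\overline D)$ be positive. Let $q_0\in L^\infty(D)$ be real with compact support in $D$, and let $\ell\in\mathbb N$, $\varepsilon>0$. There is a real $p\in C^\infty(\mathbb R^d)$ with*

$$
\operatorname{supp}p\subset\{x\in\overline D:\operatorname{dist}(x,\partial D)\le\varepsilon\},\qquad \|p\|_{C^\ell}<\varepsilon,
$$

*such that for $n=n_b+q_0+p$ every $k\in\mathbb C$ is a transmission eigenvalue.*

*The eigenfunctions can be chosen as entire functions of $k^2$, with $0\ne v\in C^\infty(\overline D)$ for every $k$. If $q_0$ is smooth, then also $u\in C^\infty(\overline D)$.*

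Taking $n_b=1$ and a small smooth $q_0\ne0$ gives a counterexample with $n\in C^\infty(\mathbb R^d)$ positive, nonconstant and arbitrarily close to $1$. In fact, contrasts with spectrum $\mathbb C$ are dense among real smooth functions supported in $\overline D$.

The background $n_b=0$ gives a discrete spectrum for every uniformly positive $n$ [1]. By Theorem 1, no smooth positive background independent of $k$ has this property.

Theorem 1 does not assert that $v$ extends beyond $\overline D$ as an incident wave. A separate, short argument shows that discreteness also fails for Herglotz incident waves.

**Theorem 2.** *Let $d\ge2$ and let $(k_j)_{j\ge1}$ be any sequence of positive numbers. There is a real radial $q\in C^\infty(\mathbb R^d)$, supported in the closed unit ball, with $q\not\equiv0$ and $|q|<1/2$, such that for each $j$ some nonzero Herglotz wave of wave number $k_j$ is not scattered by $n=1+q$.*

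In particular, the far field operator can have a kernel at every rational $k>0$. Whether this can happen on a whole interval is not decided here.

### Method

We prove Theorem 1 by a Newton iteration. Approximate eigenfunctions are polynomials in $k^2$, which turns (1) into a finite system. At each step we add small evanescent waves to $v$. They allow one scalar correction of $n$, supported in thin layers, to remove the error in all equations of the system at once (Proposition 6).

The idea of enriching a solution until the linearized equation can be solved algebraically comes from Nash's embedding theorem and Gromov's theory of underdetermined operators [7, §2.3].

## 2. Preliminaries

Extend $n_b$ to a smooth positive function on $\mathbb R^d$. Let $r$ be the signed distance to $\partial D$, positive in $D$. Put $\lambda=k^2$, $n=n_b+q$ and $u=v+\lambda w$. It suffices to find $v\neq0$ and $w\in H_0^2(D)$ for which both

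$$
E_1=(\Delta+\lambda n_b)v,\qquad E_2=\big(\Delta+\lambda(n_b+q)\big)w+qv\tag{2}
$$

vanish in $D$.

For a large parameter $\Lambda$, set

$$
N=N(\Lambda)=\Big\lfloor\frac{\log\Lambda}{\sqrt{\log\log\Lambda}}\Big\rfloor,\qquad \Lambda'=\Lambda^{5/4},\qquad m=N(\Lambda'),\qquad R=\sqrt{\log\Lambda}.
$$

We write $A\lesssim A'$ if $A\le C^{N}A'$ for all large $\Lambda$. The constant $C$ may depend on the fixed data, on fixed parameters such as the order of a derivative, and on constants in the hypotheses. It does not depend on $\Lambda$.

Thus $C^m$, $e^{CR}$ and fixed powers of $\log\Lambda$ are all $\lesssim1$. On the other hand, $C^N=\Lambda^{o(1)}$.

Let $s_\alpha=R^{-\max(\alpha-N,0)}$. We identify a vector $g=(g_\alpha)_{0\le\alpha<m}$ with the polynomial $\sum s_\alpha g_\alpha\lambda^\alpha$. Define the real matrix $S$ by

$$
(Sg)_0=0,\qquad (Sg)_\alpha=\frac{s_{\alpha-1}}{s_\alpha}\,g_{\alpha-1}\quad(\alpha\ge1).
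$$

Then $\|S\|\le R$, and

$$
\lambda g=Sg+s_{m-1}g_{m-1}\lambda^m,\qquad s_{m-1}=O(\Lambda^{-B})\ \text{ for every }B.\tag{3}
$$

The last bound holds because $(m-1-N)\log R\sim\frac18\log\Lambda\,\sqrt{\log\log\Lambda}$. We write

$$
\mathcal L=\Delta+n_bS.
$$

**Lemma 3.** *There is a linear map $\Omega\mapsto\Psi$ of norm $\lesssim1$, defined on antisymmetric $m\times m$ matrices, such that $S\Psi-\Psi S^\top=\Omega$.*

*Proof.* Identify a matrix $\Omega$ with the polynomial $\sum s_\alpha s_\beta\Omega_{\alpha\beta}\lambda^\alpha\mu^\beta$. Take the Bézoutian $\Psi=\Omega/(\lambda-\mu)$. For $\alpha>\beta$,

$$
\frac{\lambda^\alpha\mu^\beta-\lambda^\beta\mu^\alpha}{\lambda-\mu}=\sum_{\beta\le\alpha'<\alpha}\lambda^{\alpha'}\mu^{\beta'},\qquad \beta'=\alpha+\beta-1-\alpha'.
$$

The sequence $s_\alpha$ is log-concave and nonincreasing, so $s_\alpha s_\beta\le s_{\alpha'}s_{\beta'+1}\le s_{\alpha'}s_{\beta'}$. This gives the norm bound. Since $\Psi$ has degree at most $m-2$ in each variable, $(\lambda-\mu)\Psi$ corresponds exactly to $S\Psi-\Psi S^\top$. ∎

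Fix a cube $Q=(-\pi b_0,\pi b_0)^d$ containing $\overline D$.

**Lemma 4.** *Let $a$ be a real function with $\|a\|_{L^\infty(Q)}\le a_0$. For every $f\in L^2(Q;\mathbb R^m)$ there is $h\in H^2_{\rm loc}(Q;\mathbb R^m)$ with $(\Delta+aS)h=f$ and $\|h\|_{L^2(Q)}\lesssim\|f\|_{L^2(Q)}$.*

*Proof.* We use Hähner's construction [8]. Expand in the orthogonal basis $e^{\mathrm i\xi\cdot x}$, $\xi\in b_0^{-1}(\mathbb Z^d+(\frac12,0,\dots,0))$. On this basis $e^{-\tau x_1}\Delta e^{\tau x_1}$ has multiplier $-|\xi|^2+\tau^2+2\mathrm i\tau\xi_1$, of modulus at least $\tau/b_0$. It therefore has a right inverse $G$ of norm at most $b_0/\tau$. Take $\tau=2b_0(1+a_0R)$ and

$$
h=\operatorname{Re}\big[e^{\tau x_1}G(I+aSG)^{-1}e^{-\tau x_1}f\big].
$$

The estimate follows from $e^{2\pi b_0\tau}\lesssim1$. ∎

We also use the rescaled interior elliptic estimate. If $\mathcal Lg=0$ in a ball $\mathcal B\subset Q$ of centre $x$ and radius $1/(2\Lambda)$, then

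$$
|\partial^\gamma g(x)|\lesssim\Lambda^{d/2+|\gamma|}\|g\|_{L^2(\mathcal B)}.\tag{4}
$$

## 3. Evanescent waves

Take boundary normal coordinates $(x^1,\dots,x^{d-1},r)$ in a neighbourhood $U$ of a point $x_*\in\partial D$. Call a function *flat* if it vanishes to infinite order on $r=0$. Gradients are Euclidean and dot products are bilinear.

There is a smooth complex function $\Phi$ with

$$
\Phi|_{r=0}=\mathrm ix^1,\qquad \partial_r\Phi|_{r=0}=-|\nabla x^1|,\qquad \nabla\Phi\cdot\nabla\Phi\ \text{ flat}.
$$

Indeed, since $\partial_r\Phi\neq0$, the last condition determines the higher Taylor coefficients in $r$ recursively, and Borel's lemma applies. Put $t=-\operatorname{Re}\Phi$. After shrinking $U$, both $t/r$ and $|\nabla t|$ lie between positive constants.

In the same way, for $0\le j<d$ and $l\ge0$, we obtain amplitudes $A_{jl}$ such that

$$
2\nabla\Phi\cdot\nabla A_{jl}+(\Delta\Phi)A_{jl}+(\Delta+\lambda n_b)A_{j,l-1}\quad\text{is flat},\qquad A_{j,-1}=0.
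$$

Each $A_{jl}$ is a polynomial in $\lambda$ of degree at most $l$, with coefficients in $C_c^\infty(U)$. The boundary values can be prescribed. We take $A_{1l}=A_{0l}$ for all $l$. On $\partial D$ near $x_*$, we take $A_{00}=1$ and $A_{j0}=e^{x^j}$ for $2\le j<d$.

Choose a neighbourhood $U'\Subset U$ of $x_*$ on whose closure no $A_{j0}$ vanishes and

$$
\nabla\Phi,\quad \nabla\overline\Phi,\quad \xi_j:=\nabla\log(A_{j0}/A_{00})\ \ (2\le j<d)\quad\text{form a basis of }\mathbb C^d.\tag{5}
$$

This is possible because, at $x_*$, the first two vectors span the same space as $\nabla x^1,\nabla r$, and $\xi_j=\nabla x^j$ modulo $\nabla r$. We call $U'$ a *patch*.

Fix an integer $K\ge1$ and set

$$
e_j(\nu,\lambda)=e^{\nu\Phi}\sum_{l=0}^K\nu^{-l}A_{jl}(\lambda),
$$

extended by zero outside $U$. Then

$$
(\Delta+\lambda n_b)e_j=e^{\nu\Phi}\big(\nu^{-K}(\Delta+\lambda n_b)A_{jK}+\nu^2F_\nu\big),\tag{6}
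$$

where the coefficients of the polynomial $F_\nu$ are flat, uniformly for $\nu\ge1$.

Let $\Lambda\le\omega\le\Lambda^2$, and define

$$
z=e^{\omega\Phi},\qquad a_{j\alpha}=2(d\alpha+j)+1\qquad(0\le j<d,\ 0\le\alpha<m).
$$

The $a_{j\alpha}$ are distinct odd positive integers smaller than $2dm$. Let $\mathcal Y_j$ be the matrix whose $\alpha$-th column is the $\alpha$-th column of $e_j(a_{j\alpha}\omega,S)$. With $\mathbf 1=(1,\dots,1)^\top$, put

$$
y_j=\mathcal Y_j\mathbf 1,\qquad y=\sum_{j=0}^{d-1}(y_j+\overline{y_j}).
$$

On $U\cap\{r\ge-1/\omega\}$ we have $|z|^{a_{j\alpha}}|r|^l\lesssim\omega^{-l}$ for each $l$. Hence, for some $c>0$,

$$
|\mathcal L\mathcal Y_j|\lesssim\omega^{-K},\qquad|\partial^\gamma\mathcal Y_j|\lesssim\omega^{|\gamma|}e^{-c\omega r}\qquad\text{on }\{r\ge-1/\omega\}.\tag{7}
$$

The real vector function $y$ obeys the same bounds.

## 4. The linearized problem in a thin layer

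Fix $\theta\in(0,1)$, let $1\le L\le\omega^{1-\theta}$, and consider the layer

$$
Z=\{x\in U':1<\omega t(x)<2\}.
$$

### 4.1. Slow functions and envelopes

Let $J=4dm$ and $P=4KJ$. We use the classical construction of cutoffs by repeated convolution [9, §1.3]. Let $\rho_0$ be the convolution of a fixed real function in $C_c^\infty(1,\frac32)$, of integral one, with $P$ copies of $2P\,1_{[0,1/(2P)]}$. Define

$$
\rho=\prod_{0<|a|\le J}\Big(1-\frac{\partial}{2a}\Big)^{2K}\rho_0,\tag{8}
$$

where $a$ runs over integers. Then $\rho\in C_c^\infty(1,2)$ and $\int\rho=1$.

Apply each of the $P$ first-order factors in (8) to a different box function. This gives, for each $l$,

$$
\|\rho^{(l)}\|_\infty\le C_l\prod_{a=1}^J\Big(1+\frac{2P}a\Big)^{4K}=C_l\binom{2P+J}{J}^{4K}\lesssim1.
$$

The same bound holds if some factors in (8) are omitted.

A scalar, vector or matrix function $g$ is *slow of size $\sigma$*, written $g=O_s(\sigma)$, if

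$$
|\partial^\gamma g|\lesssim\sigma L^{|\gamma|}\quad\text{on }Z\quad\text{for every }\gamma.
$$

An *envelope of size $\sigma$* is a sum $\sum_{l\le l_0}g_l\,\rho^{(l)}(\omega t)$. Here $l_0$ is independent of $\Lambda$, and each $g_l=O_s(\sigma)$ vanishes outside a compact subset of $U'$.

Multiplication by a slow function of size $\sigma'$ gives an envelope of size $\sigma\sigma'$. Differentiation gives an envelope of size $\sigma\omega$. Also $|z^a\bar z^b|\lesssim1$ on $Z$ when $|a|,|b|\le J$.

**Lemma 5.** *Let $f$ be a vector envelope of size $\sigma$, and let $a,b$ be integers with $0<|a|,|b|\le J$. There is $w\in C_c^\infty(Z;\mathbb C^m)$ with*

$$
|w|\lesssim\sigma,\qquad|\mathcal Lw-z^a\bar z^bf|\lesssim\sigma\omega^{-\theta K}.
$$

*Proof.* Let $\Theta=a\Phi+b\overline\Phi$. Modulo flat functions,

$$
\nabla\Theta\cdot\nabla\Theta=4ab|\nabla t|^2,\qquad\nabla\Theta\cdot\nabla t=-(a+b)|\nabla t|^2.
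$$

Put $T=(\partial-2a)(\partial-2b)$. For $g=O_s(\sigma)$ and $\psi\in C_c^\infty(1,2)$, the product rule gives

$$
\mathcal L\Big(z^a\bar z^b\frac{g\,\psi(\omega t)}{\omega^2|\nabla t|^2}\Big)=z^a\bar z^b\big(g\,(T\psi)(\omega t)+g_0\,\psi(\omega t)+g_1\,\psi'(\omega t)\big).
$$

Here $g_0,g_1=O_s(\sigma L/\omega)$ are supported in $\operatorname{supp}g$. They include the flat terms, since $r=O(1/\omega)$ on $Z$.

By (8), each $\rho^{(l)}$ equals $T^K\varphi$ for some $\varphi\in C_c^\infty(1,2)$ whose derivatives are $\lesssim1$. Apply the formula with $\psi=T^{K-1}\varphi$. The errors have profiles $T^{K-1}\varphi$ and $T^{K-1}\varphi'$, and their coefficients are smaller by the factor $L/\omega\le\omega^{-\theta}$. Performing this reduction $K$ times proves the lemma. ∎

### 4.2. One scalar coefficient corrects the whole system

**Proposition 6.** *Let $v=O_s(V)$ be a real vector function, with $V\ge1$, and let $f$ be a real vector envelope of size $\sigma$. There are a real scalar $p\in C_c^\infty(Z)$ and $w\in C_c^\infty(Z;\mathbb R^m)$ such that*

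$$
f=p\,(v+y)+\mathcal Lw+E,
$$

$$
|\partial^\gamma p|\lesssim\sigma V\omega^{3+|\gamma|},\qquad|w|\lesssim\sigma V^2\omega^3,\qquad|E|\lesssim\sigma V^2\omega^{3-\theta K}.\tag{9}
$$

*Proof.* Write $F\sim0$ if $F$ has a representation of this form with the bounds (9), allowing complex $p$ and $w$. Write $F\sim F'$ if $F-F'\sim0$. This relation is preserved by sums of $\lesssim1$ terms. Since $v+y$ and $\mathcal L$ are real, it is also preserved by complex conjugation. It suffices to prove $f\sim0$ and take real parts.

Call $z^a\bar z^bg$ a *mixed term* if $ab\ne0$ and $g$ is an envelope of size $\sigma V^2\omega^3$. All exponents below have modulus at most $J$, so mixed terms are $\sim0$ by Lemma 5.

Write $\mathcal Y_j=Y_j\operatorname{diag}(z^{a_{j\alpha}})_\alpha$. Then

$$
Y_j=A_{j0}I+O_s(\omega^{-1}),\qquad\nabla Y_j=(\nabla A_{j0})I+O_s(\omega^{-1}).\tag{10}
$$

In particular $Y_j^{-1}=O_s(1)$. Define the dual vectors $\eta_j=\mathcal Y_j^{-\top}\mathbf 1$. Because the $a_{j\alpha}$ are distinct and odd,

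$$
y_l\eta_j^\top=Y_l\big(z^{a_{l\alpha}-a_{j\beta}}\big)_{\alpha,\beta}Y_j^{-1}=\delta_{lj}I+\sum_{\substack{a\ \mathrm{even}\\0<|a|<2dm}}O_s(1)\,z^a.\tag{11}
$$

**Step 1: even harmonics.** Let $a$ be even with $0<|a|<2dm$, and let $g$ be a vector envelope of size $\sigma$. Take $p=z^a\bar\eta_0^\top g$.

The product $pv$ consists of mixed terms. So does each $py_l$, because $a+a_{l\alpha}$ is odd and hence nonzero. By the conjugate of (11), $\sum_lp\bar y_l$ equals $z^ag$ plus mixed terms. Using conjugation as well, we obtain

$$
z^ag\sim0,\qquad\bar z^ag\sim0.\tag{12}
$$

**Step 2: transposition.** Let $X$ be a matrix envelope of size $\sigma V\omega^3$, and take $p=\bar\eta_0^\top X\eta_j$. Again $pv$ consists of mixed terms. Moreover,

$$
py_l=y_l\eta_j^\top X^\top\bar\eta_0,\qquad p\bar y_l=\bar y_l\bar\eta_0^\top X\eta_j.
$$

By (11), $p(v+y)$ equals $X^\top\bar\eta_0+X\eta_j$ plus mixed terms. Hence, for every $j$,

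$$
X\eta_j\sim-X^\top\bar\eta_0\sim X\eta_0.\tag{13}
$$

**Step 3: reduction to an antisymmetric matrix.** Take $p=\frac12(\eta_0+\bar\eta_0)^\top f$. By (11) and (12), $py\sim f$. Also $pv=\frac12vf^\top(\eta_0+\bar\eta_0)$. Using (13), we obtain

$$
f\sim-\tfrac12\,\Omega\,\eta_0,\qquad\Omega=vf^\top-fv^\top.\tag{14}
$$

Here $\Omega$ is an antisymmetric envelope of size $\sigma V$.

**Step 4: the differential relation.** Let $\Gamma_j=(\nabla\mathcal Y_j)\mathcal Y_j^{-1}$. This is a $d$-tuple of matrices, and we multiply and transpose such tuples componentwise. With $\mathbf a_j=\operatorname{diag}(a_{j\alpha})_\alpha$, (10) gives

$$
\begin{aligned}\Gamma_j&=(\nabla Y_j)Y_j^{-1}+\omega\nabla\Phi\;Y_j\mathbf a_jY_j^{-1}\\&=(\nabla\log A_{j0})I+\nabla\Phi\,\big(\omega\mathbf a_j+O_s(1)\big)+O_s(\omega^{-1}).\end{aligned}\tag{15}
$$

In particular $\Gamma_j=O_s(\omega)$. We have $\nabla\eta_j=-\Gamma_j^\top\eta_j$ and

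$$
\operatorname{div}\Gamma_j+\Gamma_j\cdot\Gamma_j=-n_bS+(\mathcal L\mathcal Y_j)\mathcal Y_j^{-1}.
$$

The last term is $\lesssim\omega^{-K}$ by (7).

Let $X$ be a matrix envelope of size $\sigma V\omega$. Differentiating twice gives

$$
\Delta(X\eta_j)=\big[\operatorname{div}(\nabla X-2X\Gamma_j^\top)+X(\operatorname{div}\Gamma_j+\Gamma_j\cdot\Gamma_j)^\top\big]\eta_j.
$$

Take $w=X\eta_j$ and $p=0$, and then use (13). This yields

$$
\big[\operatorname{div}(\nabla X-2X\Gamma_j^\top)+n_b(SX-XS^\top)\big]\eta_0\sim0\qquad(0\le j<d).\tag{16}
$$

The bracket is an envelope of size $\sigma V\omega^3$, as (13) requires.

**Step 5: all divergences can be removed.** We claim that

$$
(\operatorname{div}F)\,\eta_0\sim0\tag{17}
$$

for every $d$-tuple $F$ of matrix envelopes of size $\sigma V\omega$.

Subtracting two instances of (16) gives

$$
\operatorname{div}\big(X(\Gamma_j-\Gamma_0)^\top\big)\eta_0\sim0.\tag{18}
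$$

Since $\mathbf a_j=\mathbf a_0+2jI$ and $A_{10}=A_{00}$, formula (15) shows that

$$
G_1:=\frac{\Gamma_1-\Gamma_0}{2\omega}=(\nabla\Phi)I+O_s(\omega^{-1}).
$$

For $2\le j<d$ it also shows that

$$
(\Gamma_j-\Gamma_0)-j(\Gamma_1-\Gamma_0)=\xi_jI+(\nabla\Phi)M_j+O_s(\omega^{-1})
$$

for a matrix $M_j=O_s(1)$. Subtract $G_1M_j$ from the left side and call the result $G_j$. Then $G_j=\xi_jI+O_s(\omega^{-1})$.

By (18) and the identity $X(G_1M_j)^\top=(XM_j^\top)G_1^\top$,

$$
\operatorname{div}(XG_j^\top)\eta_0\sim0\qquad(1\le j<d).
$$

Apply the case $j=1$ to $\overline X^\top$, conjugate, and use (13). This gives

$$
\operatorname{div}(\overline{G_1}X)\eta_0\sim0.
$$

Now consider the pointwise linear map

$$
(X_1,\dots,X_d)\longmapsto\sum_{j=1}^{d-1}X_jG_j^\top+\overline{G_1}X_d.
$$

It differs by $O_s(\omega^{-1})$ from the map

$$
(X_1,\dots,X_d)\longmapsto X_1\nabla\Phi+\sum_{j=2}^{d-1}X_j\xi_j+X_d\nabla\overline\Phi,
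$$

which is uniformly invertible by (5). Hence it has an inverse that is slow of size $1$. So $F$ is the image of envelopes $X_j$ of size $\sigma V\omega$, and (17) follows.

**Step 6: conclusion.** Lemma 3 gives an envelope $X$ of size $\sigma V$ with $n_b(SX-XS^\top)=\Omega$. Apply (16) with $j=0$, and apply (17) with $F=\nabla X-2X\Gamma_0^\top$. We obtain $\Omega\eta_0\sim0$. By (14), $f\sim0$. ∎

## 5. The Newton step

Let $D^\Lambda=\{r>-1/\Lambda\}$. For a polynomial $g$ in $\lambda$, let $\|g\|_{\mathcal O}$ be the sum of the $L^2(\mathcal O)$ norms of its ordinary coefficients.

Call $(q,v,w)$ a *$(\Lambda,B)$-approximation* if:

- $q$ is real and bounded, and $v,w$ are polynomials of degree less than $N(\Lambda)$ with real coefficients in $H^2(D^\Lambda)$;
- $q$ and $w$ vanish outside $\{r\ge1/\Lambda\}$;
- the errors (2) satisfy $\|E_1\|_{D^\Lambda}+\|E_2\|_D\le\Lambda^{-B}$.

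Put $\kappa=2d+7$ and $B_0=6\kappa+4$.

**Proposition 7.** *For every integer $B\ge B_0$ there is $\Lambda_*(B)$ with the following property. Let $\Lambda\ge\Lambda_*(B)$, and let $(q,v,w)$ be a $(\Lambda,B)$-approximation with*

$$
\|q\|_\infty\le\|q_0\|_\infty+1,\qquad\|v\|_{D^\Lambda}\le2.\tag{19}
$$

*Then there is a $(\Lambda',B+1)$-approximation $(q+p,v',w')$, with $p\in C_c^\infty(\{0<r<1/\Lambda\})$, such that*

$$
\|v'-v\|_{D^{\Lambda'}}+\|w'-w\|_D\le\Lambda^{-B/20}.\tag{20}
$$

*Moreover, for $0\le l\le B$ we have $\|p\|_{C^l}\le\Lambda^{2l-B/2}$, and the $C^l(\overline D)$ norms of the coefficients of $v'$ have sum at most $\Lambda^{2l+d}$.*

*Proof.* Cover $\partial D$ by patches $U_1',\dots,U_M'$, chosen once and for all. Let $\vartheta_i$ be a subordinate partition of unity on $\partial D$. Set

$$
\epsilon=\Lambda^{-B},\qquad\delta=\epsilon^{1/10},\qquad\omega_i=\Lambda^{1+i/(5M)}\quad(0\le i\le M),\qquad\theta=\frac1{6M}.
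$$

Fix $K$ with $\theta K\ge2B+\kappa$.

In the $i$-th patch we use Sections 3 and 4 with $\omega=\omega_i$ and $L=\omega_{i-1}\le\omega_i^{1-\theta}$. Denote the resulting objects by $t_i$, $Z_i$ and $y^{(i)}$. On $Z_i$ the distance $r$ is comparable to $1/\omega_i$. Thus $Z_i\subset\{2/\Lambda'<r<1/(2\Lambda)\}$ for large $\Lambda$.

We regard polynomials as vectors, as in Section 2. The errors $E_1,E_2$ have degree at most $N$, and $s_\alpha=1$ for $\alpha\le N$. Hence the vectors $\mathcal Lv$ and $(\mathcal L+qS)w+qv$ have $L^2$ norms at most $\epsilon$.

**Step 1: solving in the interior.** Apply Lemma 4 to $\mathcal Lv$, extended by zero outside $D^\Lambda$. Subtracting the solution from $v$ gives $v^\sharp$ with

$$
\mathcal Lv^\sharp=0\ \text{ in }D^\Lambda,\qquad\|v^\sharp-v\|_{L^2(D^\Lambda)}\lesssim\epsilon.
$$

The error $E^\sharp=(\mathcal L+qS)w+qv^\sharp$ is supported in $\{r\ge1/\Lambda\}$ and has norm $\lesssim\epsilon$. A second application of Lemma 4 gives $h$ with

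$$
(\mathcal L+qS)h=-E^\sharp\ \text{ in }Q,\qquad\|h\|_{L^2(Q)}\lesssim\epsilon.
$$

Since $\mathcal Lh=0$ where $r<1/\Lambda$, estimate (4) yields

$$
\begin{aligned}|\partial^\gamma v^\sharp|&\lesssim\Lambda^{d/2+|\gamma|}&&\text{on }\{r\ge-1/(2\Lambda)\},\\|\partial^\gamma h|&\lesssim\epsilon\Lambda^{d/2+|\gamma|}&&\text{on }\{|r|\le1/(2\Lambda)\}.\end{aligned}\tag{21}
$$

**Step 2: moving the error into the layers.** In boundary normal coordinates, the equation $\mathcal Lg=0$ determines $\partial_r^lg|_{\partial D}$ from the Cauchy data $(g,\partial_rg)|_{\partial D}$. It does so through tangential differential operators of orders at most $l$ and $l-1$ respectively, whose coefficients are polynomials in $S$.

Let $h_i$ be the Taylor polynomial in $r$, of degree $K+1$, of the formal solution with Cauchy data $(\vartheta_ih,\vartheta_i\partial_rh)$. Its tangential support lies in $\operatorname{supp}\vartheta_i$, and it obeys the same bounds (21) as $h$.

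The function $\mathcal Lh_i$ vanishes to order $K$ on $\partial D$. By linearity, $h_*:=h-\sum_ih_i$ vanishes to order $K+2$. Taylor's theorem therefore gives

$$
|\mathcal Lh_i|+|h_*|+|\nabla h_*|\lesssim\epsilon\Lambda^{d/2+2}(\Lambda r)^K\qquad(0\le r\le1/(2\Lambda)).\tag{22}
$$

Let $\chi(\tau)=\int_{-\infty}^\tau\rho$, and put $\chi_i=\chi(\omega_it_i)$ and $\chi_*=\chi(\Lambda'r)$. Define

$$
\tilde h=\chi_*h-\sum_i(\chi_*-\chi_i)h_i.
$$

Each term in the sum is supported in $U_i'\cap\{1/\Lambda'\le r\le C/\omega_i\}$ and is extended by zero. Thus $\tilde h=0$ for $r\le1/\Lambda'$, and $\|\tilde h\|_{L^2}\lesssim\epsilon\Lambda^{d/2}$.

With $f_i=[\Delta,\chi_i]h_i$, we have

$$
E^\sharp+(\mathcal L+qS)\tilde h-\sum_if_i=[\Delta,\chi_*]h_*-\sum_i(\chi_*-\chi_i)\mathcal Lh_i.\tag{23}
$$

On the support of the right side, $\Lambda r\le C\Lambda^{-\theta}$. By (22), that side is $\lesssim\Lambda^{\kappa-\theta K}\le\Lambda^{-2B}$. Each $f_i$ is a real envelope on $Z_i$ of size $\sigma=\epsilon\Lambda^{d/2+3}$.

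**Step 3: correcting the index.** Put

$$
v^{(0)}=v^\sharp,\qquad v^{(i)}=v^{(i-1)}+\delta y^{(i)}.
$$

By (7) and (21), $v^{(i-1)}/\delta$ is slow on $Z_i$, of size $V=\Lambda^{d/2}/\delta$. Apply Proposition 6 to this function and to $-f_i$, and divide the resulting scalar by $\delta$. We obtain real $p_i,w_i$, smooth and compactly supported in $Z_i$, with

$$
\begin{gathered}|\partial^\gamma p_i|\lesssim\epsilon^{4/5}\Lambda^\kappa\omega_i^{|\gamma|},\qquad|w_i|\lesssim\epsilon^{4/5}\Lambda^\kappa,\\|f_i+p_iv^{(i)}+\mathcal Lw_i|\lesssim\Lambda^{-2B}.\end{gathered}\tag{24}
$$

Here we used $\sigma V^2\omega_i^3\le\epsilon^{4/5}\Lambda^\kappa$. Define

$$
p=\sum_ip_i,\qquad v'=v^{(M)},\qquad w'=w+\tilde h+\sum_iw_i.
$$

**Step 4: the new errors.** By (7), $|\mathcal Lv'|\lesssim\Lambda^{-2B}$ on $D^{\Lambda'}$. The supports give $pw=0$ and $qw_i=0$. Therefore

$$
\begin{aligned}(\mathcal L+(q+p)S)w'+(q+p)v'={}&\Big[E^\sharp+(\mathcal L+qS)\tilde h-\sum_if_i\Big]\\&+\sum_i\big[f_i+p_iv^{(i)}+\mathcal Lw_i\big]\\&+q(v'-v^\sharp)+\sum_ip_i(v'-v^{(i)})\\&+pS(w'-w).\end{aligned}
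$$

The first two lines on the right are $\lesssim\Lambda^{-2B}$, by (23) and (24).

The third line is $O(e^{-c\Lambda^\theta})$ for some $c>0$, by (7). Indeed, $\omega_jr$ is at least a constant multiple of $\Lambda^\theta$ on $\operatorname{supp}q$ when $j\ge1$, and on $Z_i$ when $j>i$.

The last line has $L^2$ norm $\lesssim\epsilon^{8/5}\Lambda^{2\kappa}$. Since $B\ge B_0$,

$$
\tfrac85B-2\kappa>\tfrac54(B+1).
$$

Both vector errors are thus $o\big((\Lambda')^{-B-1}\big)$.

Now return to polynomials. Since $s_\alpha\le1$, the polynomial norm is $\lesssim$ the vector norm. Replacing $S$ by $\lambda$ adds $s_{m-1}$ times a term of norm $\lesssim1$, which is negligible by (3). Hence $(q+p,v',w')$ is a $(\Lambda',B+1)$-approximation for large $\Lambda$.

Finally, (7), (21) and (24) give

$$
\begin{gathered}\|v'-v\|_{D^{\Lambda'}}+\|w'-w\|_D\lesssim\Lambda^{-B/10},\\\|p\|_{C^l}\lesssim\Lambda^{-4B/5+\kappa+6l/5},\qquad\|v'\|_{C^l(\overline D)}\lesssim\Lambda^{d/2+6l/5}.\end{gathered}
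$$

These imply the remaining assertions. All constants are uniform over approximations satisfying (19), so the threshold $\Lambda_*(B)$ is uniform as well. ∎

## 6. Proof of Theorem 1

**The first approximation.** Fix an integer $B_1\ge\max(B_0,4\ell+4)$, and let $\Lambda_1$ be large. Consider the polynomial $e_0(\Lambda_1,\lambda)$ of Section 3, in any patch, with $K=B_1+1$.

Its norm on $D^{\Lambda_1}$ is $O(\Lambda_1^{-1/2})$, and its value at $\lambda=0$ has $L^2(D)$ norm comparable to $\Lambda_1^{-1/2}$. Taking the real or the imaginary parts of its coefficients gives a real polynomial $v_1$ with

$$
\|v_1\|_{D^{\Lambda_1}}\le1,\qquad\|v_1(0)\|_{L^2(D)}\ge c\Lambda_1^{-1/2}.\tag{25}
$$

By (6), $(\Delta+\lambda n_b)v_1$ has norm $O(\Lambda_1^{-B_1-1})$. Since $q_0$ has compact support in $D$, the product $q_0v_1$ is exponentially small in $\Lambda_1$. Thus $(q_1,v_1,w_1)=(q_0,v_1,0)$ is a $(\Lambda_1,B_1)$-approximation. We also require $\Lambda_1\ge\Lambda_*(B_1)$.

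**Iteration.** Apply Proposition 7 repeatedly, with $\Lambda_{j+1}=\Lambda_j^{5/4}$. Set $B_{j+1}=B_j+1$ if $\Lambda_{j+1}\ge\Lambda_*(B_j+1)$, and $B_{j+1}=B_j$ otherwise. Then $\Lambda_j\ge\Lambda_*(B_j)$ for all $j$, and $B_j\to\infty$.

At step $j$, the increments of $q$ in $C^\ell$, and of $v$ and $w$ in the norms of (20), are at most $\Lambda_j^{-2}$. For large $\Lambda_1$ we have $\sum_j\Lambda_j^{-2}\le2\Lambda_1^{-2}$. Hence (19) persists, and we obtain approximations $(q_j,v_j,w_j)$ for all $j$.

**Convergence.** Since $B_j\to\infty$, the series $p=\sum_j(q_{j+1}-q_j)$ converges in $C^\infty(\mathbb R^d)$. Its support lies in $\{0\le r\le1/\Lambda_1\}$, and $\|p\|_{C^\ell}\le2\Lambda_1^{-2}$. For large $\Lambda_1$ these are the required properties of $p$. Put $q=q_0+p$.

On any fixed disc in the $\lambda$-plane, evaluating a polynomial of degree less than $N(\Lambda_{j+1})$ costs only a factor $\Lambda_j^{o(1)}$. By (20), $v_j$ and $w_j$ converge in $L^2(D)$, locally uniformly in $\lambda$, to entire functions $v$ and $w$.

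For fixed $l$ and large $j$, interpolation between $L^2(D)$ and $H^{2l}(D)$ gives

$$
\|v_{j+1}(\lambda)-v_j(\lambda)\|_{H^l(D)}\le\Lambda_j^{-B_j/40+2l+d},
$$

again locally uniformly in $\lambda$. Thus $v$ is entire with values in $C^\infty(\overline D)$.

The errors (2) tend to zero for every $\lambda$. Extending $w$ and $qv$ by zero, we obtain

$$
(\Delta+\lambda n_b)v=0\ \text{ in }D,\qquad\big(\Delta+\lambda(n_b+q)\big)w=-qv\ \text{ in }\mathbb R^d.\tag{26}
$$

The second equation holds across $\partial D$ because each $w_j$ has compact support in $D$. It shows that $w\in H^2(\mathbb R^d)$. Since $w$ is supported in $\overline D$, it belongs to $H_0^2(D)$.

If $q_0$ is smooth, then $q$ is smooth and flat on $\partial D$. In that case $qv$ is smooth on $\mathbb R^d$, and so is $w$ by elliptic regularity.

**Nontriviality.** By (25),

$$
\|v(0)\|_{L^2(D)}\ge c\Lambda_1^{-1/2}-2\Lambda_1^{-2}>0.
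$$

So the entire function $(v,w)$ has only isolated zeros, each of finite order. Divide it by a scalar entire function with the same zeros and multiplicities. The resulting pair still solves (26) and is nonzero for every $\lambda$.

If $v(\lambda)=0$, then $w(\lambda)$ is a compactly supported solution of $(\Delta+\lambda n)w=0$, so it vanishes by unique continuation. Hence $v(\lambda)\ne0$ for every $\lambda$. With $u=v+\lambda w$, this is a nonzero solution of (1) for every $k\in\mathbb C$. ∎

## 7. Proof of Theorem 2

In this section $s=|x|$. For a bounded radial $q$, a number $k>0$ and an integer $l\ge1$, let $\phi_q$ be the regular solution of

$$
(s^{2l+d-1}\phi')'+k^2(1+q)s^{2l+d-1}\phi=0,\qquad\phi(0)=1.
$$

If $Y_l$ is a spherical harmonic of degree $l$, then $s^l\phi_qY_l$ solves $\Delta u+k^2(1+q)u=0$. For $q=0$ it is a Herglotz wave.

The Volterra equation

$$
\phi_q(s)=1-k^2\int_0^s\sigma^{1-2l-d}\int_0^\sigma\tau^{2l+d-1}(1+q)\phi_q\,d\tau\,d\sigma
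$$

shows that $\phi_q$ depends smoothly on $q\in L^\infty$. It also shows that, for fixed $k$, $\phi_q\to1$ as $l\to\infty$, uniformly for $s\in[0,1]$ and $|q|\le1$.

For $q$ supported in the closed unit ball, set

$$
F_{k,l}(q)=\int_0^1q\,\phi_q\phi_0\,s^{2l+d-1}ds=-k^{-2}\big(\phi_q'\phi_0-\phi_q\phi_0'\big)(1).
$$

If $F_{k,l}(q)=0$, then $\phi_q=c\phi_0$ on $s\ge1$ for some $c\ne0$. The Herglotz wave $c\,s^l\phi_0Y_l$ is then not scattered. At such a $q$, differentiating the Wronskian gives

$$
F_{k,l}'(q)\psi=c^{-1}\int_0^1\psi\,\phi_q^2\,s^{2l+d-1}ds.\tag{27}
$$

Start with a real $q\in C_c^\infty(0,1)$ satisfying $\max|q|=1/4$. Suppose inductively that $q\in C_c^\infty(0,1)$ satisfies $F_{k_i,l_i}(q)=0$ for $i<j$, with distinct $l_i$.

The corresponding weights in (27) vanish to different orders at $0$. They are therefore linearly independent on $(0,\frac12)$.

Choose $a\in(\frac12,1)$ with $\operatorname{supp}q\subset(0,a)$, and a nonzero $\beta\ge0$ in $C_c^\infty(a,1)$. The implicit function theorem gives a continuous curve

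$$
q_\tau=q+\tau\beta+\psi_\tau,\qquad\psi_0=0,
$$

along which the $j-1$ earlier conditions still hold. Here $\psi_\tau$ lies in a finite-dimensional subspace of $C_c^\infty(0,\frac12)$.

Fix $\tau_0>0$ so small that $\|q_\tau-q\|_{C^j(\mathbb R^d)}\le2^{-j-3}$ for $|\tau|\le\tau_0$. As $l\to\infty$, the contribution of $(0,a)$ to $F_{k_j,l}(q_{\pm\tau_0})$ is $O(a^{2l})$. The contribution of $\pm\tau_0\beta$ has sign $\pm$ and is exponentially larger.

Choose $l_j$ large and distinct from the earlier degrees. By the intermediate value theorem, $F_{k_j,l_j}(q_\tau)=0$ for some $|\tau|<\tau_0$. Replace $q$ by this $q_\tau$ and continue.

The resulting sequence converges in $C^\infty(\mathbb R^d)$. Its limit is radial, is supported in the closed unit ball, and satisfies $1/8\le\max|q|\le3/8$. By continuity, $F_{k_j,l_j}(q)=0$ for every $j$. ∎
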